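\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\sz}{\mathsf s}
\newcommand{\ti}{\mathsf t}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\supp}{\operatorname{supp}}

\title[Blow-up for the modified Zakharov-Kuznetsov equation]{Finite time blow-up for the defocusing modified Zakharov-Kuznetsov equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Cauchy problem of the defocusing modified Zakharov-Kuznetsov equation on $\R^d$. For every sufficiently large $d$, we construct a real solution with initial datum in $H^\infty(\R^d)$ which becomes singular at one point in finite time, and whose norm in the scaling critical space $H^{d/2-1}(\R^d)$ tends to infinity. Hence the smallness assumption in the known global well-posedness theorem cannot be removed. The solution is an infinite cascade of weakly nonlinear wave packets.
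\end{abstract}
\maketitle

\section{Introduction}
We study the Cauchy problem of the defocusing modified Zakharov-Kuznetsov equation
\begin{equation}\label{mZK}
\begin{cases}
\partial_tu+\partial_{x_1}\Delta u=\partial_{x_1}(u^3),\quad (t,x)\in\R\times\R^d,\\
u(0,\cdot)=u_0,
\end{cases}
\end{equation}
for real valued $u$. This is the cubic counterpart of the plasma model of \cite{ZK}. Smooth solutions conserve the mass $\int u^2$ and the positive energy $\int\frac12|\nabla u|^2+\frac14u^4$. The scaling $u\mapsto\lambda u(\lambda^3t,\lambda x)$ preserves $\dot H^{s_c}$ with $s_c=d/2-1$, so \eqref{mZK} is energy supercritical for $d\ge5$. By the energy method \cite{Kato}, each $u_0\in H^\infty=\bigcap_sH^s$ has a unique maximal solution which is continuous with values in $H^\infty$. It can be continued, in either time direction, as long as its $H^s$ norm stays bounded for some $s>d/2+1$.

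Much is known at low regularity. For $d=2$, see \cite{LP,RV,Kin,CK}. For $d=3$, Gr\"unrock \cite{Gr} treated the whole subcritical range. For all $d\ge3$, Kinoshita \cite{Kin} proved that data which are small in $H^{s_c}(\R^d)$ give global solutions. Since the energy is positive, it is natural to ask whether smallness is needed. The purpose of this paper is to show that it is needed in high dimensions, even for smooth data.

Our main results are the following.
\begin{thm}\label{main}
There exists $d_0$ such that for every $d\ge d_0$ there are $T\in(0,\infty)$ and a real valued solution $u\in C([0,T);H^\infty(\R^d))$ of \eqref{mZK} with
\[
\lim_{t\uparrow T}\|u(t)\|_{L^d}=\infty .
\]
In particular, $\|u(t)\|_{H^{s_c}}$ and $\|u(t)\|_{L^\infty}$ tend to infinity. Moreover, $u(t)$ converges in $C^\infty_{\rm loc}(\R^d\setminus\{0\})$ as $t\uparrow T$.
\end{thm}
\begin{thm}\label{small}
Let $d\ge d_0$ and $0\le s<s_c$. There are $H^\infty$ data with arbitrarily small mass, energy and $H^s$ norm whose solutions blow up in arbitrarily short time.
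\end{thm}
\begin{proof}
Rescale the solution of Theorem \ref{main} and let $\lambda\to\infty$.
\end{proof}

Let us compare Theorem \ref{main} with earlier work. The known blow-up results for the cubic equation concern the focusing sign and solutions close to a soliton \cite{FHRY,BGMY,CLY,LY}. To our knowledge, no blow-up from $H^\infty$ data was known for a defocusing equation of Zakharov-Kuznetsov type. For other equations, defocusing blow-up was found by Tao \cite{Tao2} for Schr\"odinger systems and by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for the scalar Schr\"odinger equation; see also \cite{BCGS,OA1}. The real scalar wave equation was settled recently in \cite{CIP,SWZ}. Our proof does not use a self-similar profile. The dimension $d_0$ which it gives is very large, and we make no claim for $5\le d<d_0$.

We describe the mechanism. All our waves are cylindrical and converge to a subspace of large codimension $D$. One step of the cascade multiplies the frequency by a large number $\La$, in three stages.
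\begin{enumerate}
\item Six strong waves, the \emph{pumps}, are parametrically unstable. They amplify exponentially small seeds into thin shells which overtake them.
\item After some focusing, most of these shells act as moving \emph{mirrors}. A mirror transfers a weak \emph{signal} almost completely to a neighbouring frequency. Polynomially many transfers raise the frequency of the signals by a factor comparable to $\La$.
\item Triples of signals radiate the next six pumps.
\end{enumerate}
A step loses a fixed power of $\La$ in amplitude, while focusing gains a power proportional to $D$. The cascade is completed before any of the waves left behind reaches the subspace.

Several ideas come from elsewhere. Building a singularity as a self-replicating machine was proposed by Tao \cite{Tao1}. Letting each layer amplify the next is the method of C\'ordoba and Mart\'inez-Zoroa \cite{CM}, which has led to unforced blow-up in fluid equations \cite{OA2,ABC,Zh,Dai}. There a layer amplifies much higher frequencies directly. Here a parametric instability at most doubles the time frequency, which is the reason for stage (2). Chains of resonant quartets appear in \cite{CKSTT}, multiphase expansions in \cite{JMR}, and the backward construction of an exact solution in \cite{Me}. Parametric amplifiers and Bragg mirrors are standard devices of nonlinear optics.

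Section 2 contains the parameters and the function spaces. In Section 3 we construct the frequencies, and in Section 4 we solve a model problem for the amplitudes. Section 5 proves the key proposition, which provides an approximate solution. Theorem \ref{main} is deduced in Section 6.

We write $A\lesssim B$ if $A\le KB$ with $K$ independent of the step $n$ of the cascade, and $o(1)$ refers to $n\to\infty$. We fix a radial function $\psi$ of Gevrey class $3/2$ with $0\le\psi\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$. We put
\[
E[U]=\partial_tU+\partial_{x_1}\Delta U-\partial_{x_1}(U^3).
\]

\section{Preliminaries for Theorem \ref{main}}
Write $d=1+q+D$ with $q=300$, and
\[
x=(x_1,y,z)\in\R\times\R^q\times\R^D,\qquad Y=(x_1,y),\qquad r=|z|.
\]
We work in $t\le0$, and the blow-up time will be $0$. For $n\in\mathbb N$ let
\[
\La_n=3^{4n^2},\qquad N_n=\prod_{m<n}\La_m,\qquad \e_n=N_n^{-1/2},\qquad T_n=N_n^{-5/2}.
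\]
We usually omit the index $n$, and a prime refers to level $n+1$. Put
\begin{gather*}
F=\La^{1/4},\quad w=\La^{-B_1},\quad h=w^{3/2},\quad \Gamma=w^{-3},\quad M=\Gamma^{100},\\
\ell=\La^{-B_2},\qquad \alpha=F^{-(D-1)/2}.
\end{gather*}
The large integers $B_1,B_2,D$ are chosen in this order, and then $n\ge n_0$ with $n_0$ large. Constants $C_0$ are independent of $B_1,B_2,D$. Constants $C_1$ may depend on $B_1$, and constants $C$ on $B_1$ and $B_2$. \emph{None of them depends on $D$ or $n$.} Implicit constants and $c>0$ may depend on $D$; such factors are absorbed by one power of $\La$. Note that $\La'=\La^{1+o(1)}$ and that $\e$ is smaller than any fixed negative power of $\La$.

The \emph{variables of level $n$} are $(t/T_n,r/\e_n,Y)$, again denoted by $(t,r,Y)$. A \emph{frequency} is a vector $k=(\tau,\xi,\rho,\eta)\in\R^3\times\R^q$, and $\eta$ is its \emph{flat part}. We set
\[
\Omega(k)=\tau-\xi(\xi^2+\rho^2+|\eta|^2),\quad v_k=2\xi\rho,\quad
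\T_k=\partial_t-v_k\partial_r+i\e^{-1}\Omega(k),\quad g=r^{1-D}.
\]
We call $v_k$ the speed, the lines $r+v_kt={\rm const}$ the rays, and solutions of $\T_kA=0$ free waves. The wave with frequency $k$ and amplitude $A(t,r,Y)$ is
\begin{equation}\label{wave}
N^{3/4}\sqrt g\,A\exp\bigl(i\e^{-1}(\tau t+\rho r)+i\e^{-2}(\xi x_1+\eta\cdot y)\bigr).
\end{equation}
The operator $T_n(\partial_t+\partial_{x_1}\Delta)$ of the original variables replaces $A$ by $(\T_k+\e\mathcal R_k)A$. Here $\mathcal R_k$ is a differential operator of order three whose coefficients are polynomials in $k,\e,1/r$. Similarly, $T_n\partial_{x_1}$ of a product of three waves is the wave with frequency $k=k_1+k_2+k_3$ and amplitude $(i\xi+\e^2\partial_{x_1})(gA_1A_2A_3)$. At level $n+1$ the wave \eqref{wave} is described by
\begin{equation}\label{change}
t'=\La^{5/2}t,\quad r'=F^2r,\quad k'=(\La^{-3}\tau,\La^{-1}(\xi,\rho,\eta)),\quad A'=\La^{-3/4}\alpha^{-2}A.
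\end{equation}

We use the Gevrey norms
\[
\|f\|_\lambda=\sum_\beta\frac{\lambda^{|\beta|}}{(|\beta|!)^2}\|\partial^\beta f\|_{L^\infty}.
\]
They are submultiplicative, and in a product each factor need only be measured on the support of the product. For $\lambda_1<\lambda$ and real $\Phi$ we have
\begin{equation}\label{gev}
\begin{gathered}
\|\partial f\|_{\lambda_1}\le\frac{C_0\lambda}{(\lambda-\lambda_1)^2}\|f\|_\lambda,\qquad
\|f\|_{\lambda_1}\le\|f\|_{L^\infty}+\frac{\lambda_1}\lambda\|f\|_\lambda,\\
\|e^{i\Phi}\|_\lambda\le\exp(\|\Phi\|_\lambda-\|\Phi\|_{L^\infty}).
\end{gathered}
\end{equation}

\begin{lem}\label{L:gev}
Let $K\ge2$ and $K^{-1}\le r_2-r_1\le2$. On $[-2,0]\times[r_1,r_2]\times[-1,1]^{q+1}$ consider a system of at most $K$ equations
\[
\partial_rZ_i-v_i^{-1}\partial_tZ_i=\sum_jb_{ij}Z_j+f_i,\qquad v_i\ge3/2,\quad\|b_{ij}\|_{1/K}\le K.
\]
Suppose that $\|Z\|_{L^2}\le K\|f\|_{L^2}$ for all $Z$ in a space of smooth functions which is invariant under $\partial_t$ and $\nabla_Y$. Then for such $Z$ and $\lambda_1<\lambda\le K^{-C_0}$,
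\[
\|Z\|_{\lambda_1}\le(\lambda-\lambda_1)^{-C_0}\|f\|_\lambda .
\]
\end{lem}
\begin{proof}
Let $[Z]$ be the sum defining $\|Z\|_\lambda$ with $L^2$ in place of $L^\infty$, truncated at some order. Let $[Z]_0$ be its part without $r$-derivatives. Apply the hypothesis to the derivatives of $Z$ in $(t,Y)$. In each commutator at least one derivative falls on $b$, so
\[
[Z]_0\le K[f]+\lambda K^{C_0}[Z]_0.
\]
The equation itself gives
\[
[Z]\le[Z]_0+\tfrac23[Z]+\lambda K^{C_0}[Z]+\lambda[f].
\]
Hence $[Z]\le C_0K[f]$ for small $\lambda$. We remove the truncation and conclude by Sobolev's inequality and the $L^2$ version of \eqref{gev}.
\end{proof}

\section{Construction of the frequencies}
Fix a small positive $\theta\in2^{1/4}\mathbb Q$. By Liouville's inequality,
\begin{equation}\label{liou}
|P(\theta)|\gtrsim H^{-3}\quad\text{if $0\ne P\in\Z[X]$ has degree at most $3$ and height at most $H$.}
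\end{equation}
A frequency has \emph{type} $(a,b)\in\Z^2$ if $\xi=a+b\theta$ and $\rho=a-b\theta$. Its speed is then $2(a^2-b^2\theta^2)$. Put
\[
\kappa=1/\theta,\qquad c_0=c_1=\kappa^2,\qquad c_2=(1+\sqrt\theta)\kappa^2.
\]
For $l=0,1,2$, let $\bar P_l^\pm$ be the frequency of type $(1,\pm2)$ with $\tau=c_l\xi$ and $\eta=\pm(c_l-2-8\theta^2)^{1/2}e_1$. Then $\Omega(\bar P_l^\pm)=0$.

\begin{defn}
Six frequencies $P_l^\pm$ of types $(1,\pm2)$ are \emph{admissible pumps} if $\Omega(P_l^\pm)=0$, $|P_l^\pm-\bar P_l^\pm|\le\La^{-1/2}$, and the Gram determinant of their flat parts is at least $\La^{-C_*}$. The absolute constant $C_*$ is fixed below.
\end{defn}

\begin{defn}
Let admissible pumps and $\delta\in[0,1]$ be given, and put $\Sigma_l=P_l^++P_l^-$. A \emph{pair} of family $l$ consists of two frequencies $S,I$ with
\[
S+I=\Sigma_l,\qquad\Omega(S)=0,\qquad\Omega(I)=\e\delta,
\]
where $S$ has type $(1,0)$ if $l=0$ and type $(1,\pm1)$ if $l=1,2$. We call $I$ the \emph{idler}.

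A \emph{chain} of length $J$ consists of a pair $(p_0,I^0)$ of family $0$, pairs $(S_j^l,I_j^l)$ of the families $l=1,2$, and signs $\sigma_j^l$, for $0\le j<J$, such that
\[
p_{j+1}:=p_j+\sigma_j^1S_j^1+\sigma_j^2S_j^2\quad\text{satisfies}\quad\Omega(p_{j+1})=0.
\]
Its $j$-th \emph{mirror} is $\{S_j^1,I_j^1,S_j^2,I_j^2\}$. Its \emph{signals} are $I^0$ and the $p_j$.
\end{defn}

We use $18$ chains, divided into six triples. If $G_1,G_2,G_3$ are the last signals $p_J$ of a triple, we call $G_1+G_2+G_3$ a \emph{new pump}. The \emph{modes of level $n$} are the pumps, the members of the chains and the new pumps. The pumps and all $p_j$ and $S_j^1$ are called \emph{basic}. Every mode is an integer combination of at most five basic frequencies.

\begin{prop}\label{P:freq}
For any admissible pumps and $\delta\in[0,1]$ there are $18$ chains of a common length $J\le\La^6$ with the following properties.
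\begin{enumerate}
\item[(i)] The speed $v_j$ of $p_j$ is the same in all chains, $2\le v_j\le2(\La/3)^2$, and $|v_{j+1}-v_j|\ge8\theta^2$. The type of $p_J$ is $(\La/3,\pm2\La/3)$. All modes satisfy $\xi\ge1/2$ and $|k|\lesssim\La^3$.
\item[(ii)] After the change \eqref{change}, the new pumps are admissible at level $n+1$.
\item[(iii)] Any $200$ basic frequencies are linearly independent.
\item[(iv)] Let $k$ be an integer combination of at most $100$ basic frequencies, not only of pumps, whose coefficients are bounded by $M^2$ and have an odd sum. Then either $k$ or $-k$ is a mode, or $|\Omega(k)|\ge\La^{-C_1}$.
\end{enumerate}
\end{prop}
\begin{proof}
\underline{Step 1: Pairs.} Fix the family $l$ and the type of $S$. Since $\xi_S+\xi_I=2$, the pairs are parametrized by a sphere:
\[
\eta_S=\mathbf c+\zeta,\qquad\mathbf c=\tfrac12\xi_I\eta_{\Sigma_l},\qquad|\zeta|=R=\kappa(1+O(\sqrt\theta)).
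\]
Here $\mathbf c=o(1)$, and $\tau_S=c_l\xi_S+o(1)$ in $C^1$ as a function of $\zeta$. Let $k=\mu S+k_0$ with $k_0$ fixed and $\xi_k\ne0$. On the sphere, $\Omega(k)$ is affine:
\begin{equation}\label{affine}
\Omega(k)={\rm const}-2\mu\xi_k\,\mathbf n(k)\cdot\zeta,\qquad\mathbf n(k)=\eta_k|_{\zeta=0}-\frac{\xi_S}{\xi_k}\mathbf c.
\end{equation}

\underline{Step 2: Steering.} In this step the constants in $O(\cdot)$ do not depend on $\theta$. Put $a_*=\La/3$, which is odd. The triple assigned to $\bar P_l^\pm=(\tau,\xi,\rho,\eta)$ aims at the three targets
\[
\tfrac13(\La^3\tau,\La\xi,\La\rho,\La\eta)+(0,0,0,\nu_i),\qquad\nu_i\perp e_1,\quad\sum\nu_i=0,\quad|\nu_i|^2=\tfrac89\La^2c_l.
\]
These satisfy $\Omega=0$ and have time frequency $\tau_*=(9+O(\sqrt\theta))\kappa^2a_*^3$.

In each mirror one of $S_j^1,S_j^2$ has type $(1,1)$ and the other has type $(1,-1)$. A \emph{sum step} has $\sigma_j^1=\sigma_j^2=1$. It adds $(2,0)$ to the type and $(2+O(\sqrt\theta))\kappa^2$ to $\tau$. A \emph{difference step} has opposite signs. It adds $(0,\pm2)$ to the type and $\pm\sqrt\theta\kappa^2(1+O(\sqrt\theta))$ to $\tau$, and these two signs can be prescribed independently.

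Starting from type $(1,0)$, we perform sum steps until $a=a_*$. After each of them except the last, we insert $2\La^4$ difference steps with $b$ alternating between $2$ and $0$. After the last one, we raise $b$ to $2a_*$ and perform $2\La^4$ further steps with $b$ alternating between $2a_*-2$ and $2a_*$. For $\bar P_l^-$ we change the sign of $b$. This gives the assertions on speeds and types.

In each difference step we move $\tau$ towards $\kappa^2a^3$ if $a<a_*$, and towards $\tau_*$ if $a=a_*$. Then $\tau/(\kappa^2a^3)\in[1/10,10]$ throughout, and $\tau=\kappa^2(a^3+O(\sqrt\theta))$ before each sum step. The condition $\Omega(p_j)=0$ reads
\[
|\eta_j|=\varrho_j:=(\tau_j/\xi_j-\xi_j^2-\rho_j^2)^{1/2},
\]
and $\varrho_j/(\kappa a)\in[1/4,4]$. A difference step changes $\varrho_j$ by $O(\sqrt\theta\kappa)$. A sum step lowers it by
\[
\kappa\Bigl(a-\sqrt{(a^3+2)/(a+2)}\Bigr)+O(\sqrt\theta\kappa),
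\]
and the bracket lies in $[0,1]$. Thus $|\varrho_{j+1}-\varrho_j|\le1.1\kappa$.

First neglect the $o(1)$ terms of Step 1. Let $\hat\eta_j=\eta_j/|\eta_j|$ and choose the direction of $\eta_{j+1}$ so that
\[
\kappa/2\le\sqrt{\varrho_j\varrho_{j+1}}\,|\hat\eta_{j+1}-\hat\eta_j|\le\kappa.
\]
The last $\La^2$ such moves suffice to reach the direction of the target. We have $\kappa/2\le|\eta_{j+1}-\eta_j|\le3\kappa/2$. Hence we can write $\eta_{j+1}-\eta_j=\sigma_j^1\zeta^1+\sigma_j^2\zeta^2$, with $\zeta^1,\zeta^2$ on their spheres, so that $\zeta^2$ has a component of length at least $\kappa/2$ orthogonal to $\eta_j,\eta_{j+1},e_1$.

Now restore the $o(1)$ terms, and move $\zeta^1$ arbitrarily by at most $\La^{-1}$. We must solve $\Omega(p_{j+1})=0$ for $\zeta^2$. In the last step of the third chain of a triple we also impose $\Omega(G_1+G_2+G_3)=0$. These equations prescribe the lengths of the corresponding flat parts, and they hold up to $o(1)$ at the point just found. Their gradients and the normal of the sphere are, up to $o(1)$, the directions of $\eta_{j+1}$, $e_1$ and $\zeta^2$, which are uniformly independent. By the implicit function theorem, the solutions contain a piece of manifold of size $\sim1$ at distance $o(1)$ from this point. By \eqref{affine}, they form a sphere.

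In summary, each $\zeta$ in turn, including that of $p_0$, may be chosen anywhere in a cap of radius $\La^{-1}$ on a sphere of radius $\sim1$ and dimension at least $q-3$. As we aim anew at every step, errors do not accumulate. Each $p_J$ is at bounded distance from its target.

\underline{Step 3: Generic choices.} Each choice creates one basic frequency. Consider an affine function whose gradient along the affine hull of the sphere has size at least $\gamma$. It is smaller than $\gamma\lambda^2$ in absolute value on a fraction at most $\La^q\lambda$ of the cap. So we can keep polynomially many such functions polynomially far from zero.

We first require the new flat part to have distance at least $\La^{-C_0}$ from the span of any $200$ earlier ones. This is possible since $q-2>200$, and $C_0$ does not depend on $C_*$. We obtain (iii), with polynomial lower bounds for the Gram determinants of the flat parts. Applied to the $18$ frequencies $p_J$, this bound fixes $C_*$ and completes (ii).

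For (iv), consider the choice which creates the last basic frequency occurring in $k$, and let $(S,I)$ be the pair being chosen. Then $\mu\ne0$ in \eqref{affine}. Also $|\xi_k|\ge\La^{-C_1}$ by \eqref{liou}, since $a$ is odd for $k$. Let $p=p_{j+1}$ and $P=G_1+G_2+G_3$ be the frequencies on which $\Omega=0$ is imposed in this choice. If one or both constraints are absent, omit the corresponding terms below. It suffices to show that $\mathbf n(k)$ has distance at least $\La^{-C_1}$ from the span of $\mathbf n(p)$ and $\mathbf n(P)$.

The frequencies $S,I,p,P$ generate the same group as the new basic frequency, $\Sigma_l$, $p_j+\sigma_j^1S_j^1$ and $G_1+G_2$. These four involve disjoint sets of basic frequencies, with coefficients $\pm1$. If $k$ is outside this group, the desired bound follows from the independence of the flat parts. Otherwise $k=m_1S+m_2I+m_3p+m_4P$, and since $\xi_P=3\xi_p$,
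\[
\mathbf n(k)-m_3\mathbf n(p)-m_4\mathbf n(P)=\xi_S\Bigl(\frac{m_1}{\xi_S}+\frac{m_2}{\xi_I}+\frac{m_3+m_4/3}{\xi_p}-\frac1{\xi_k}\Bigr)\mathbf c,
\]
where $\xi_k=m_1\xi_S+m_2\xi_I+(m_3+3m_4)\xi_p$. By independence and \eqref{liou} we are done, unless the bracket vanishes identically when each $\xi=a+b\theta$ is regarded as the linear form $aX_0+bX_1$.

Suppose that it does, and that $S$ belongs to a mirror. The forms $\xi_S,\xi_I,\xi_p$ are pairwise non-proportional, since $p$ has odd $a$ and even $b$. Comparing poles, exactly one of $m_1$, $m_2$, $m_3+m_4/3$ is nonzero, and its term equals $1/\xi_k$. In the first two cases we find $k=\pm S$ or $\pm I$. In the third, $(3m_3+m_4)(m_3+3m_4)=3$, so $k=\pm p$ or $\pm P$.

Finally let $S=p_0$, so that $\xi_S=\xi_I=1$. Then $m_1+m_2=\pm1$, that is, $\pm k=S+m(S-I)$ with $m\in\Z$. We compute $\Omega(\pm k)=-4m(m+1)R^2-m\e\delta$. This has absolute value at least $1$ unless $k=\pm S$ or $\pm I$.
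\end{proof}

\section{The model problem}
\subsection{Supports}
We use the variables of level $n$. Pumps and mirrors have the speeds
\[
v_P=2(1-4\theta^2)<v_M=2(1-\theta^2)<2.
\]
The new pumps have speed $\hat v=\La^2v_P$, and $v_j\le\hat v/8$, $v_J=\hat v/9$. Put $s=r+v_Mt$. \emph{Generation $j$} is the set of all $18$ signals $p_j$, together with the idlers $I^0$ if $j=0$.

We choose lines $L_j$ of speed $v_j$ in the $(t,r)$ plane such that $L_j$ meets $L_{j+1}$ at a point with $s=s_j$, and:
\begin{itemize}
\item $s_0>\dots>s_{J-1}$ lie in $F^{-1}[1,1+\La^{-3}]$ and are $\La^{-C_0}$-separated;
\item no three of the lines pass within $\La^{-C_0}$ of a common point;
\item $r+\hat vt=4F^{-2}$ at $L_{J-1}\cap L_J$.
\end{itemize}
To do so, pick the $s_j$ successively in separated intervals of length $\La^{-11}$. Varying $s_j$ translates $L_{j+1}$ at a rate at least $\La^{-C_0}$. We can thus keep $L_{j+1}$ polynomially far from earlier parallel lines and from all earlier crossing points. By \eqref{liou}, two speeds are equal or differ by at least $\La^{-C_0}$, so the second condition follows. A translation in time at fixed $s$ gives the third. All points $L_j\cap L_{j+1}$ have $t<0$ and $r=F^{-1}(1+O(\La^{-2}))$.

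We assign a closed \emph{support} to each mode other than the pumps. \emph{Station $j$} is the strip $s_j-36h\le s\le s_j$. In it we place $18$ disjoint slabs of width $h$, which are the supports of the $j$-th mirrors of the chains.

All modes of a generation have the same support, which we define as $s$ decreases. For $s\ge s_0$, generation $0$ occupies the times within $w$ of $L_0$. In station $j$, generations $j$ and $j+1$ both occupy the region swept out from the entering time interval by curves with speeds between $v_j$ and $v_{j+1}$. After that, each continues along its own rays. The common support of the new pumps is the union of the forward rays of speed $\hat v$ from the support of generation $J$. All supports are intersected with $\{t\le0,\ |Y|\le2\cdot4^{-n}\}$.

Generation $j$ stays within $\La^{C_0}w$ of $L_j$. For large $B_1$ it follows that
\begin{equation}\label{where}
r\ge(2F)^{-1}\ \text{ for mirrors and signals},\qquad r'+v_Pt'\ge3\ \text{ for new pumps}.
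\end{equation}
Also, the modes whose supports contain a given point form a configuration in the following sense. A \emph{configuration} is a union of at most two generations, at most one mirror, possibly the set of pumps, and possibly the set of new pumps, subject to two rules:
\begin{itemize}
\item if it contains a $j$-th mirror, it contains both or neither of the generations $j$ and $j+1$;
\item if it contains generation $J$, it contains the new pumps.
\end{itemize}

\begin{lem}\label{L:closed}
A mode which is a linear combination of elements of a configuration belongs to that configuration.
\end{lem}
\begin{proof}
By Proposition \ref{P:freq} (iii) we may compare coefficients of basic frequencies. For each absent mode we give a linear functional which vanishes on the configuration but not on the mode. For $P_l^\pm$, take the difference of the coefficients of $P_l^+$ and $P_l^-$. For a member of a $j$-th mirror, take the coefficient of its $S_j^1$.

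For $p_j$, and for $I^0$ if $j=0$, take the coefficient of $p_j$. Add that of $p_{j\pm1}$ if the mirror in the configuration links these two signals. This functional vanishes on the configuration, except possibly on one new pump. In that case generation $J$ is absent, and we subtract the analogous functional for $p_J$ in another chain of the triple. If the new pumps are absent, so is generation $J$, and we use the functional for $p_J$.
\end{proof}

\subsection{The model equations}
The pairs of level $n+1$ are called \emph{new pairs}. We assign the following sizes $\sz_k$, in the variables of level $n$:
\[
\begin{array}{c|c|c|c|c}
\text{mirrors}&\text{signals}&\text{new pumps}&\text{new mirrors}&\text{new signals}\\ \hline
\alpha&\alpha^{4/3}&\alpha^2&\alpha^2\alpha'&\alpha^2\alpha'^{\,4/3}
\end{array}
\]
Let $\Pi_M$ and $\Pi_P$ be the sums of $|A_k|^2$ over the mirror modes and over the new pumps. Put $A_{-k}=\overline{A_k}$ and $\chi_1=\psi(8Fr)$. In each chain let $W_j=A_{\sigma_j^1S_j^1}A_{\sigma_j^2S_j^2}$ and $W_{-1}=W_J=0$. The model equations for a mirror mode $k$, a signal $p_j$, a new pump $P=G_1+G_2+G_3$, and a new pair with $S+I=P^++P^-$ are
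\begin{align}
\T A_k&=3i\xi g\,(2\Pi_M-|A_k|^2)A_k,\label{M1}\\
\T A_{p_j}&=6i\xi g\,(\Pi_MA_{p_j}+W_{j-1}A_{p_{j-1}}+\overline{W_j}A_{p_{j+1}}),\label{M2}\\
\T A_P&=3i\xi g\bigl(2\Pi_M+\chi_1(2\Pi_P-|A_P|^2)\bigr)A_P+6i\xi g\,A_{G_1}A_{G_2}A_{G_3},\label{M3}\\
\T A_S&=6i\xi g\,(\Pi_PA_S+A_{P^+}A_{P^-}\overline{A_I}).\label{M4}
\end{align}
Here $\T$ and $\xi$ belong to the mode on the left. For $I^0$ we keep only the first term on the right of \eqref{M2}. Equation \eqref{M4} also holds with $S$ and $I$ exchanged. The system is triangular, and \eqref{M2} has the conservation law
\begin{equation}\label{cons}
\sum_j(\partial_t-v_j\partial_r)\frac{|A_{p_j}|^2}{\xi_{p_j}}=0.
\end{equation}

We will have to discard a small set of rays. A \emph{ray cutoff} is a function $\chi:\R\to[0,1]$ with $\|\chi\|_{\Gamma^{-7}}\le C_0$ which equals $1$ on $[0,1/2]$ outside a set of measure at most $\Gamma^{-1}$.

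\begin{prop}\label{P:acc}
Let $\chi$ be a ray cutoff. For each pair of level $n$ there is a free wave $A_S^0$, supported in the support of $S$ and in $\{r+v_St\in\supp\chi\}$, with $\|A_S^0\|_{\Gamma^{-8}}\le\Gamma\sz_S$, such that the following holds.

Solve \eqref{M1}--\eqref{M3} for $r\le2$ with data $A_S=A_S^0$, $A_I=(\xi_I/\xi_S)^{1/2}A_S^0$ at $r=2$ for the pairs, and zero data for the other modes. In the region $r\le(4F)^{-1}$, the new pumps have the form
\begin{equation}\label{pump}
A_P'=a_P(\varsigma,Y)e^{i\Phi_P},\qquad\Phi_P=\frac3{2\rho_P'}\Bigl(2\sum_Q|a_Q|^2-|a_P|^2\Bigr)\int_{r'}^\infty\chi_1g'
\end{equation}
in the variables of level $n+1$, where $\varsigma=r'+v_Pt'$. We have $|a_P|^2\lesssim\Gamma'$, and $a_P=0$ for $\varsigma\le3$. For $|Y|\le2\cdot4^{-n-1}$ the function $a_P$ does not depend on $Y$, and
\begin{equation}\label{flat}
|a_P|^2=(1+o(1))\Gamma',\qquad|\partial_\varsigma a_P|\lesssim F^{-1}|a_P|\qquad(5\le\varsigma\le2n).
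\end{equation}
\end{prop}
\begin{proof}
We use the coordinates $(t,s)$ and put $u_j=v_j-v_M\ge2\theta^2$. For the two pairs of a mirror take
\[
A_S^0=\mu\,\psi(4^nY)\tilde\chi(s)e^{i\gamma_Ss}.
\]
Here $\tilde\chi$ is $\chi$ times a Gevrey cutoff to the slab which equals $1$ except within $\Gamma^{-1}$ of its ends. For the initial signal take
\[
A_{p_0}^0=\mu_0\,\psi(2\cdot4^nY)\chi(r+2t)\psi(2\tilde t/w)e^{i\omega_0\tilde t},
\]
where $\tilde t$ is the time measured from $L_0$ at fixed $s$. The constants $\mu,\gamma_S,\mu_0,\omega_0$ are chosen below. Since $\psi(4^nY)=1$ wherever the signals are nonzero, the signals depend on $Y$ only through the factor $\psi(2\cdot4^nY)$, which we omit.

\underline{Step 1: One mirror.} Consider the $j$-th mirror of a chain, and let $g_j\sim\alpha^{-2}$ be the value of $g$ at $L_j\cap L_{j+1}$. Define $\mu$ by
\begin{equation}\label{pi}
6g_j\mu^2h\Bigl(\frac{\xi_j\xi_{j+1}}{u_ju_{j+1}}\Bigr)^{1/2}=\frac\pi2,\qquad\xi_j=\xi_{p_j}.
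\end{equation}
Equation \eqref{M1} multiplies each free wave by $\exp(iK\mu^2\tilde\chi^2\int_r^2g)$ with a real constant $K=O(1)$. Near the crossing point this phase has first and second derivatives at most $\La^{C_0}/h$ when $\tilde\chi$ is replaced by $1$. We linearize it. Where $\tilde\chi=1$, and within $\La^{C_0}w$ of the crossing point,
\begin{equation}\label{frozen}
6g\Pi_M=\Pi_0+O(\La^{C_0}w/h),\qquad6gW_j=W_*e^{i(\varpi_jt+\gamma s)}+O(\La^{C_0}w^2/h^2).
\end{equation}
Here $\Pi_0,W_*,\varpi_j$ are constants, $|W_*|=6g_j\mu^2$ and $|\varpi_j|\le\La^{C_0}/h$. The number $\gamma$ is at our disposal through $\gamma_S$. Define $\omega_J=0$ and $\omega_j=\omega_{j+1}-\varpi_j$.

In the slab we use the approximation
\[
A_{p_j}\approx f(t)e^{i\omega_jt}X_0(s),\qquad A_{p_{j+1}}\approx f(t)e^{i\omega_{j+1}t+i\gamma s}X_1(s),
\]
where $f$ is a translate of $\psi(2t/w)$. Neglecting $\partial_tf$ and the errors in \eqref{frozen}, equation \eqref{M2} becomes
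\begin{align*}
-u_j\partial_sX_0&=i(\xi_j\Pi_0-\omega_j)X_0+i\xi_j\overline{W_*}X_1,\\
-u_{j+1}\partial_sX_1&=i(\xi_{j+1}\Pi_0-\omega_{j+1}+u_{j+1}\gamma)X_1+i\xi_{j+1}W_*X_0.
\end{align*}
Choose $\gamma$ so that the two diagonal coefficients agree after division by $u_j$ and $u_{j+1}$. Then $|\gamma|\le\La^{C_0}/h$. By \eqref{pi}, a solution which enters the slab with $X_1=0$ leaves it with $X_0=0$. The quantity $u_j|X_0|^2/\xi_j+u_{j+1}|X_1|^2/\xi_{j+1}$ is conserved. In the slabs of the other chains we use the same approximation with $W_*=0$, which only produces a constant phase.

\underline{Step 2: The whole chain.} Joining these pieces by free waves gives an approximate solution of \eqref{M2}, continuous in $s$. Its defect is supported in the slabs and in time intervals of length $2w$. It is at most $\La^{C_0}\mu_0(w^{-1}+w^2h^{-2})$ where $\tilde\chi=1$, and at most $\La^{C_0}\mu_0h^{-1}$ elsewhere. Thus its norm is at most $\La^{C_0}\mu_0w^{1/2}$ in $L^1_sL^\infty_t$ and $\La^{C_0}\mu_0w$ in $L^1_sL^2_t$. The factor $\chi(r+2t)$ causes an initial error $O(\mu_0w^{3/2})$ in $L^2_t$. By \eqref{cons}, the errors $e_j$ satisfy
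\[
\sup_s\|e_j\|_{L^2_t}\le\La^{C_0}\mu_0w.
\]

We need a pointwise bound for $e_J$. Integrate the identity \eqref{cons} for $e_{J-1},e_J$, with its source term, over the part of the last slab which precedes a ray of speed $v_J$. Only $e_{J-1}$ has a flux through this ray. Since $|v_J-v_{J-1}|\ge8\theta^2$, the norm of $e_{J-1}$ in $L^2_s$ along the ray is at most $\La^{C_0}\mu_0w$. The norm of $gW_{J-1}$ there is at most $\La^{C_0}h^{-1/2}$. Integration of the equation for $e_J$ along the ray gives
\[
\|e_J\|_{L^\infty}\le\La^{C_0}\mu_0w^{1/4}.
\]
Consequently, after the last station each $A_{G_i}$ is a free wave equal to
\[
\mu_0K_i\bigl(\psi(2\tilde t/w)+O(\La^{C_0}w^{1/4})\bigr),\qquad\La^{-C_0}\le|K_i|\le\La^{C_0},
\]
and supported in $|\tilde t|\le\La^{C_0}w$, where $\tilde t$ is now measured from $L_J$. Inside the last station it is at most $\La^{C_0}\mu_0$. We fix $B_1$ so large that all the quantities $\La^{C_0}w^{1/4}$ tend to zero.

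\underline{Step 3: The new pumps.} First solve \eqref{M3} without the term containing $\chi_1$. Since all new pumps have the same speed, \eqref{where} shows that this term only adds the phase in \eqref{pump}. If $\varsigma\ge5$, the ray crosses generation $J$ after the last station and meets no mirror afterwards. In terms of $\sigma=r+\hat vt/9$,
\[
a_P(\varsigma)=\La^{-3/4}\alpha^{-2}\,\frac{27i\xi_P}{4\hat v}\int g\Bigl(\frac{9\sigma-F^{-2}\varsigma}8\Bigr)A_{G_1}A_{G_2}A_{G_3}(\sigma)\,d\sigma .
\]
For $\varsigma\le2n$ the argument of $g$ is $F^{-1}(1+O(n/F))$. By Step 2, the modulus of the integral is $(1+o(1))$ times the integral of the modulus. Hence \eqref{flat} holds for a suitable $\mu_0$ with $\mu_0^3\le\La^{C_0}w^{-1}\Gamma'^{1/2}\alpha^4$. For all other $\varsigma$ we estimate the source in absolute value, using $g\lesssim\alpha^{-2}$ on its support, and obtain $|a_P|^2\lesssim\Gamma'$. The bounds on $A_S^0$ follow from the formulas and \eqref{gev}.
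\end{proof}

\subsection{Amplification of the new pairs}
In this subsection we use the variables of level $n+1$, but write $n$ for $n+1$ and omit the primes. Let $|Y|\le2\cdot4^{-n}$, and let $v$ be the speed of a pair. On the ray $r+vt=s$, with $0\le s\le1/2$ and $1\le r\le n$, put $X=(A_S/\sqrt{\xi_S},\overline{A_I}/\sqrt{\xi_I})$. Then \eqref{M4}, with a source $f$, reads
\begin{equation}\label{ode}
-\partial_rX=\frac iv\mathsf J\Bigl(\mathsf H-\delta\,{\rm diag}(0,1)\Bigr)X+f,\qquad\mathsf J={\rm diag}(1,-1).
\end{equation}
The Hermitian matrix $\mathsf H$ has the entries
\[
\mathsf H_{11}=6g\xi_S\Pi_P,\qquad\mathsf H_{22}=6g\xi_I\Pi_P,\qquad\mathsf H_{12}=6g\sqrt{\xi_S\xi_I}A_{P^+}A_{P^-}.
\]
It depends on the pair only through its family and type, so there are five such systems. For $r\ge R_1:=2\theta^{-2}$ we have $\varsigma\ge5$ on the ray, and there we write $i\mathsf H_{12}/v=\beta e^{i\vartheta}$ with $\beta>0$. We impose the boundary condition
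\begin{equation}\label{entr}
X_1=e^{i\vartheta}X_2\quad\text{at }r=n.
\end{equation}
Define the weight
\[
\phi(r)=\frac\Gamma2\int_1^r\bigl(1-\psi(\tilde r/R_1)\bigr)g(\tilde r)\,d\tilde r,\qquad\text{so that }\phi(n/2)\ge c\Gamma.
\]

We know little about the pumps in the layer $3\le\varsigma\le5$. The next proposition deals with this by averaging in $\delta$.

\begin{prop}\label{P:amp}
There are $\delta\in[0,1]$ and a ray cutoff $\chi$ with the following property. For $s\in\supp\chi$, the problem \eqref{ode}, \eqref{entr} with prescribed $X_1(1)$ has a unique solution, and
\[
\|e^\phi X\|_{L^\infty}\le\Gamma^{C_0}\bigl(|X_1(1)|+\|e^\phi f\|_{L^2}\bigr).
\]
\end{prop}
\begin{proof}
Let $\mathcal D_s=-iv\mathsf J\partial_r+\mathsf H$ on $[1,n]$, with the conditions \eqref{entr} and $X_1(1)=X_2(1)$. This operator is self-adjoint. For $f=0$, \eqref{ode} is the differential equation $(\mathcal D_s-\delta/2)(e^{i\delta r/2v}X)=0$. If $\mathsf H$ is replaced by $0$, the spectrum is an arithmetic progression with step $\sim1/n$. Since $|\mathsf H|\lesssim\Gamma$, the operator $\mathcal D_s$ has $O(n\Gamma)$ eigenvalues in $[-2,2]$.

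Let $\mathsf d(s)$ be the minimum of $1$ and the distances from $\delta/2$ to the five spectra. By Fubini's theorem we can choose $\delta$ so that $\{s:\mathsf d(s)\le4\Gamma^{-3}\}$ has measure $O(n\Gamma^{-2})$.

We claim that $\mathsf d$ has Lipschitz constant $O(\Gamma^2)$. Regard $\mathsf H$ as a function of $(\varsigma,r)$. By Proposition \ref{P:acc}, $|\partial_r\mathsf H|\lesssim\Gamma^2$ everywhere, and $|\partial_\varsigma\mathsf H|\lesssim\Gamma^2$ outside $3\le\varsigma\le5$. Two nearby rays $s_1,s_2$ are related by a diffeomorphism of $[1,n]$ which is $O(|s_1-s_2|)$-close to the identity in $C^1$ and preserves $\varsigma$ where $2\le\varsigma\le6$. Compose an eigenfunction of $\mathcal D_{s_1}$ with eigenvalue in $[-2,2]$ with this map, and multiply its second component by a phase linear in $r$ to restore \eqref{entr}. The result is an approximate eigenfunction of $\mathcal D_{s_2}$ with error $O(\Gamma^2|s_1-s_2|)$. This proves the claim.

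Mollifying the indicator function of $\{\mathsf d\ge2\Gamma^{-3}\}\cap[\Gamma^{-2},1/2-\Gamma^{-2}]$ at scale $\Gamma^{-7}$ now gives a ray cutoff $\chi$ with $\mathsf d\ge\Gamma^{-3}$ on its support. There the self-adjoint problem is solvable with a bound $\Gamma^{C_0}$, in $L^2$ and hence, by the equation, in $L^\infty$.

A nonzero homogeneous solution of \eqref{ode}, \eqref{entr} satisfies $|X_1|=|X_2|$ everywhere, so it can be normalized by $X_1(1)=1$. Subtracting a linear function to satisfy the condition at $r=1$, we see that it is bounded by $\Gamma^{C_0}$. Adding a multiple of it, we obtain existence, uniqueness, and the estimate without the weight.

It remains to insert the weight on $[R_1,n]$. After removal of a common phase, $X_\pm=X_1\pm e^{i\vartheta}X_2$ satisfy
\[
-\partial_rX_\pm=\pm\beta X_\pm+i\beta_1X_\mp+O(|f|),\qquad2\beta_1=\frac{\mathsf H_{11}+\mathsf H_{22}-\delta}v+\partial_r\vartheta.
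\]
By \eqref{pump} and \eqref{flat}, up to relative errors $O(\theta)+o(1)$ with absolute constants,
\[
\beta=3\Gamma g,\qquad(\mathsf H_{11}+\mathsf H_{22})/v=36\Gamma g,\qquad\partial_r\vartheta=-33\Gamma g.
\]
Since $\Gamma g\gg1$, we get $\beta-|\beta_1|\ge\Gamma g\ge2\partial_r\phi$. Therefore
\[
-\partial_r\bigl(e^\phi(|X_+|-|X_-|)\bigr)\ge\tfrac12\Gamma ge^\phi(|X_+|+|X_-|)-C_0e^\phi|f|.
\]
Integrate over $[R_1,n]$, using $X_-(n)=0$ and $\phi(R_1)=0$. This bounds $e^\phi X$ in $L^1$, and the equation then bounds it in $L^\infty$.
\end{proof}

We start at level $n_0$ with any admissible pumps, $\delta=0$ and $\chi=1$. Applying Propositions \ref{P:freq}, \ref{P:acc} and \ref{P:amp} in turn, we fix the modes, the waves $A_S^0$, the numbers $\delta$ and the ray cutoffs at all levels.

\section{Proof of the key proposition for Theorem \ref{main}}
Put $\ti_n=-nT_n/8$. The following statement is in the original variables, and its Gevrey norms involve only derivatives in $(r,Y)$.

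\begin{prop}\label{key}
If $D$ is large enough, there is a smooth real function $U(t,r,Y)$ on $\{\ti_{n_0+1}\le t\le0,\ r>0\}$, vanishing for $r\ge2\e_{n_0}$, with the following properties.
\begin{enumerate}
\item[(a)] On $\{2\e_{n+1}\le r\le2\e_n\}$ we have $\|U(t)\|_{N_n^{-2}}\le N_n$, and $U$ vanishes unless $t\ge-2T_n$ and $|Y|\le2\cdot4^{-n}$.
\item[(b)] On the same set, $\|E[U](t)\|_{N_n^{-2}}$ is at most $e^{-c\Gamma_{n+1}}$ for $\ti_n<t<\ti_{n+1}$, and at most $e^{-M_{n-1}/3}$ for all other $t$.
\item[(c)] $\int_{\ti_{n_0+1}}^{\ti_n}\|\nabla(U^2)\|_{L^\infty}\,dt=o(\Gamma_n)$.
\item[(d)] $\|U(t)\|_{L^d}\to\infty$ as $t\uparrow0$.
\end{enumerate}
\end{prop}

We construct $U$ inductively on the \emph{blocks} $\{F^{-2}\le r\le2,\ t\le0\}$, in the variables of level $n$. Block $n$ overlaps block $n-1$ in the collar $1\le r\le2$.

\subsection{The amplitude equations}
The modes of block $n$ are the mirrors, signals and new pumps of level $n$, and the new pairs. The support of a new pair consists of its incoming rays at level $n+1$, restricted to $1\le r'\le n+1$ and to the support of the ray cutoff of that level. By \eqref{where}, the modes present at any point form a configuration of level $n$ or $n+1$.

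Let $m=(m_k)$ be a family of integers indexed by these modes, with $|m|=\sum|m_k|$ odd and at most $M$. Put $k(m)=\sum m_kk$, and let $\mathcal S_m$ be the intersection of the supports of the modes with $m_k\ne0$. Suppose that $\mathcal S_m\ne\emptyset$. By Proposition \ref{P:freq} (iv) and Lemma \ref{L:closed}, one of the following holds:
\begin{itemize}
\item $k(m)=\pm k$ for a mode $k$ whose support contains $\mathcal S_m$;
\item $|\Omega(k(m))|\ge\La^{-C_1}$, in which case we call $m$ \emph{nonresonant}.
\end{itemize}
Here combinations of new pumps alone are treated at level $n$.

We seek $U$ as a sum of waves \eqref{wave} with amplitudes $A_m$, where $m$ is nonresonant or $|m|=1$. In the latter case we identify $m$ with $\pm k$. We always require $A_{-m}=\overline{A_m}$ and $\supp A_m\subset\mathcal S_m$. An index is \emph{new} if it involves a new pair. For the moment, amplitudes with new indices are functions on $r'\le n+1$. Put $\sz_m=\alpha^{10}$ for nonresonant $m$. Let $\phi_m$ be the weight of Proposition \ref{P:amp} if $m$ is new, and $0$ otherwise. We use the norms
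\[
\nn A_\lambda=\sum_m2^{|m|}\sz_m^{-1}\|e^{\phi_m}A_m\|_\lambda .
\]

For nonresonant $m$, let $[A^3]_m$ be the sum of $A_{m_1}A_{m_2}A_{m_3}$ over $m_1+m_2+m_3=m$. For a mode $k$, let $[A^3]_k$ be the sum over all triples with $|m_1+m_2+m_3|\le M$ and total frequency $k$. Up to the products with $|m_1+m_2+m_3|>M$, the equation $E[U]=0$ follows from
\begin{equation}\label{amp}
(\T_{k(m)}+\e\mathcal R_{k(m)})A_m-(i\xi_{k(m)}+\e^2\partial_{x_1})\bigl(g[A^3]_m\bigr)=0 .
\end{equation}
The left side is supported in $\mathcal S_m$. For nonresonant $m$ we divide it by $i\e^{-1}\Omega(k(m))$. We write the resulting system as $\F^0(A)+\F^1(A)=0$. For a mode, $\F^0$ is the left side minus the right side of its model equation. For nonresonant $m$, we let $\F^0(A)_m=A_m$.

We say that a linear or trilinear map is \emph{bounded by $K$} if it has norm at most $K$ from $\nn\cdot_\lambda$ to $\nn\cdot_{\lambda-\ell/M^2}$ for all $\lambda\in[\ell/4,\ell]$.

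\begin{lem}\label{L:rem}
The trilinear part of $\F^0$ is bounded by $\La^C$. The linear and trilinear parts of $\F^1$ are bounded by $\La^C\alpha^{1/3}$. Their components for new pairs are bounded by $\La^C\alpha^{2/3}$, and their nonresonant components by $\e^{1/2}$.
\end{lem}
\begin{proof}
A product which contributes to a new index has a new factor, by Lemma \ref{L:closed}. Hence the weights $2^{|m|}e^{\phi_m}$ cause no loss. Terms with a factor $\e$ are bounded by $\e^{1/2}$ by \eqref{gev}. This covers the nonresonant components.

By \eqref{where}, on the support of $k$ the quantity $\sqrt g\,\sz_k$ is $O(1)$ for mirrors and new pumps, $O(\alpha^{1/3})$ for signals, and $O(\alpha')$ for new pairs. For new pumps it is $O(\alpha)$ where $r\ge(8F)^{-1}$. Products with a nonresonant factor are therefore bounded by $\La^C\alpha^6$. It remains to examine the relations $k_1+k_2+k_3=k$ among modes and their negatives. Call a relation trivial if two of the $k_i$ cancel.

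\underline{Case 1: $k$ belongs to a mirror.} A factor which is not a mirror mode gains $\alpha^{1/3}$. Different mirrors have disjoint supports, and the four modes of a mirror are independent. So only the terms in \eqref{M1} remain.

\underline{Case 2: $k$ is a signal.} Three mirror factors are excluded by Lemma \ref{L:closed}. We gain $\alpha^{1/3}$ unless $k_1,k_2$ come from a mirror and $k_3$ from a signal. Then $k_1+k_2$ does not involve $S_j^1,\Sigma_1,\Sigma_2$. Hence it is $0$ or $\pm(p_{j+1}-p_j)$, which gives \eqref{M2}.

\underline{Case 3: $k$ is a new pump.} A factor from a new pair gains $\alpha'$. Suppose there is none. A mirror mode or a signal involves only one chain, whereas $k$ involves three. So the only relation without a pump factor is $G_1+G_2+G_3=k$, and relations with one pump and two mirror factors are trivial. Relations among three pumps are trivial by independence, and they gain $\alpha^2$ where $\chi_1\ne1$. All other terms gain $\alpha^{1/3}$.

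\underline{Case 4: $k$ belongs to a new pair.} Two factors from new pairs gain $\alpha'^{\,2/3}$. With exactly one such factor, the relation is trivial or has the form $P^++P^--I=S$ or $P^++P^--S=I$. This gives \eqref{M4}.
\end{proof}

\subsection{The inductive step}
Our induction hypothesis is the following.

\smallskip
$(H_n)$ \emph{In the collar $1\le r\le2$, the function constructed so far has amplitudes $A^{\rm old}$ which involve only pairs of level $n$ and indices with $|m|\le M_{n-1}$. There are free waves $A_I^0$ for the idlers which, together with the waves $A_S^0$ of Proposition \ref{P:acc}, satisfy in the collar}
\begin{gather*}
\nn{A^{\rm old}-A^0}_\ell\le\alpha^{1/3},\qquad\|A_I^0\|_\ell\le3\Gamma\sz_I,\\
\bigl\|\xi_S|A_I^0|^2-\xi_I|A_S^0|^2\bigr\|_\ell\le\alpha^{1/3}\sz_I^2 .
\end{gather*}

For $n=n_0$ we take $A_I^0=(\xi_I/\xi_S)^{1/2}A_S^0$ and $A^{\rm old}=A^0$. The hypothesis does not prescribe the phases of the idlers. They do not affect the other modes in the model, and this keeps errors from accumulating from block to block.

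Assume $(H_n)$. We define the model solution $A^*$. Take the solution in Proposition \ref{P:acc}. Keep all its potentials, but solve the resulting linear equations for the idlers with the data $A_I^0$. For the new pairs, solve \eqref{M4}, \eqref{entr} with $A_S$ equal at $r'=1$ to the wave $A_S^0$ of level $n+1$. The nonresonant amplitudes are zero.

We apply Lemma \ref{L:gev} successively to \eqref{M2}, to \eqref{M3} without its self-interaction, and to the system for $e^\phi X$. The $L^2$ estimates come from \eqref{cons}, integration along rays, and Proposition \ref{P:amp}. Boundary data are removed by subtracting a cutoff of a free wave. Condition \eqref{entr} becomes invariant under $\partial_t$ when $X_2$ is multiplied by the boundary value of $e^{i\vartheta}$ on its ray. The explicit phases are estimated by \eqref{gev}.

It follows that the potentials, the phases, and all components $\sz_k^{-1}e^{\phi_k}A_k^*$ except the idlers of level $n$ have norm at most $\La^{C_1}$ at a radius $\La^{-C_1}$. These quantities do not depend on $A^{\rm old}$. We fix $B_2$ much larger than these constants $C_1$. Then Lemma \ref{L:gev} applies to the same systems at all radii up to $\ell$, and $\nn{A^*}_{7\ell/8}\le\La^C$.

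Let $\mathcal L$ be the derivative of $\F^0$ at $A^*$, in which the potentials $|A_I|^2$ of the mirrors are replaced by their values in Proposition \ref{P:acc}. By $(H_n)$, both $\F^0(A^*)$ and $D\F^0(A^*)-\mathcal L$ are of size at most $\La^C\alpha^{1/3}$ at radii up to $3\ell/4$.

\begin{lem}\label{L:inv}
On families which vanish for $r\ge7/4$, the operator $\mathcal L$ has a right inverse $\mathcal G$, bounded by $\La^C$ at radii up to $3\ell/4$. The family $\mathcal Gf$ has the required supports and vanishes for $r\ge7/4$. For each new pair it satisfies \eqref{entr}, and its $S$-component vanishes at $r'=1$.
\end{lem}
\begin{proof}
On nonresonant components $\mathcal L$ is the identity. We solve $\mathcal LZ=f$ for the modes in the order \eqref{M1}--\eqref{M4}, treating the components already found as sources.

For a mirror mode or a new pump write $A_k^*=a_ke^{i\Phi_k}$, where $\Phi_k$ is the phase due to the self-interaction, and put
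\[
Z_k=e^{i\Phi_k}(z_k+ia_k\Psi_k),\qquad\Psi_k\text{ real}.
\]
It suffices to solve a scalar transport equation with real potential for $z_k$, and then an equation $(\partial_t-v_k\partial_r)\Psi_k=\sum_{\tilde k}K_{k\tilde k}\,g\operatorname{Re}(\overline{a_{\tilde k}}z_{\tilde k})$. The sum runs over the mirror or over the new pumps, and $K_{k\tilde k}$ are real constants, multiplied by $\chi_1$ for the pumps. For the pumps we use that $\Psi_k=0$ on the support of the source of $a_k$.

For the signals we use \eqref{cons}, integrated over $t\le0$; the boundary term at $t=0$ has the good sign. The supports were defined as domains of influence of this system. For the new pairs we use Proposition \ref{P:amp} on each ray. In every case Lemma \ref{L:gev} converts the $L^2$ bound into the desired one.
\end{proof}

Let $\chi_0$ denote multiplication of the new amplitudes by $\psi(2r'/(n+1))$, and put $\F(A)=\F^0(A)+\F^1(\chi_0A)$. Let $\chi_2(r)$ be a Gevrey cutoff equal to $1$ for $r\ge7/4$ and to $0$ for $r\le5/4$. Define
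\begin{gather*}
A^{(0)}=\chi_2A^{\rm old}+(1-\chi_2)A^*,\\
e^{(j)}=\F(A^{(j)})-\chi_2\F(A^{\rm old}),\qquad A^{(j+1)}=A^{(j)}-\mathcal Ge^{(j)}.
\end{gather*}
Each $e^{(j)}$ vanishes for $r\ge7/4$. In the collar, $A^*-A^0$ has norm at most $\La^C\alpha^2$. So $(H_n)$ and Lemma \ref{L:rem} show that $A^{(0)}-A^*$ and $e^{(0)}$ have norm at most $\La^C\alpha^{1/3}$ at radius $2\ell/3$. With $Z=\mathcal Ge^{(j)}$,
\[
e^{(j+1)}=\F(A^{(j)}-Z)-\F(A^{(j)})+\mathcal LZ.
\]
Hence, at the cost of $O(\ell/M^2)$ in the radius,
\[
\nn{e^{(j+1)}}\le\La^C\bigl(\alpha^{1/3}+\nn{A^{(j)}-A^*}+\nn{e^{(j)}}\bigr)\nn{e^{(j)}}
\]
as long as the bracket is small. \emph{We now choose $D$ so large that $\La^C\alpha^{1/100}\le1$ for all the constants $C$ in this section.} Then the norm of $e^{(j)}$ is halved at each step. After $M$ steps we obtain $A=A^{(M)}$ with
\begin{equation}\label{final}
\nn{A-A^*}_{\ell/2}\le\La^C\alpha^{1/3},\qquad\nn{\F(A)-\chi_2\F(A^{\rm old})}_{\ell/2}\le2^{-M}.
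\end{equation}
We define $U$ on block $n$ by the amplitudes $\chi_0A$. It agrees with the previous function for $r\ge7/4$.

We verify $(H_{n+1})$. For the new pairs, let $A^0$ be the free waves which agree with $A$ at $r'=1$. By Lemma \ref{L:inv}, their $S$-components are exactly the prescribed ones. By \eqref{final} and Lemma \ref{L:rem}, the new pairs solve \eqref{M4}, with the actual amplitudes of the pumps, up to a relative error $\La^C\alpha^{2/3}$. In the new collar the pumps vanish, and the nonresonant amplitudes have norm at most $\e^{1/3}$. Integration along rays, with Lemma \ref{L:gev}, gives the first inequality of $(H_{n+1})$.

Equation \eqref{M4} conserves $\xi_S|A_I|^2-\xi_I|A_S|^2$ along rays, whatever the pumps are, and this quantity vanishes at $r'=n+1$ by \eqref{entr}. This gives the third inequality. For the second, the model idler has modulus $(\xi_I/\xi_S)^{1/2}|A_S^0|$ in the collar. Its derivatives contribute a negligible amount at radius $\ell$, by \eqref{gev} and the choice of $B_2$, and we conclude by \eqref{final}. All these estimates hold at radius $\ell/4\ge\ell'$, and the change of variables \eqref{change} only decreases derivatives.

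\subsection{Proof of Proposition \ref{key}}
For $t\ge\ti_{n_0+1}$ no wave is present in the collar of block $n_0$, so we can extend $U$ by zero. In block $n$, all spatial frequencies are at most $N\La^C$. Thus (a) follows from \eqref{wave} and \eqref{final}.

The error $E[U]$ in block $n$ has four sources. The truncation $|m|\le M$ and the remainder in \eqref{final} contribute at most $e^{-M/2}$, because of the weights $2^{|m|}$. The term $\chi_2\F(A^{\rm old})$ gives $\chi_2$ times the error of block $n-1$ in the collar, which is $O(e^{-M_{n-1}/2})$. Finally, $\F^0(\chi_0A)-\F^0(A)$ has only new components and is supported in $(n+1)/2\le r'\le n+1$. There $e^{-\phi}\le e^{-c\Gamma'}$, and the original time lies in $(\ti_n,\ti_{n+1})$. This proves (b).

In the part $r\ge(4F)^{-1}$ of block $n$, \eqref{pi} and \eqref{final} give $T_n|\nabla(U^2)|\le\La^{C_0}/h\le\Gamma$. In the other part, Proposition \ref{P:acc}, \eqref{where} and \eqref{final} give
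\[
T_{n+1}|\nabla(U^2)|\lesssim\Gamma'(3+|t'|)^{1-D}+\alpha^{1/4},\qquad|t'|\le2\La^{5/2}.
\]
Before the time $\ti_n$, only the blocks $m<n$ contain waves. So the integral in (c) is $\lesssim\sum_{m<n}\Gamma_m+\Gamma_n/n=o(\Gamma_n)$.

For (d), let $-T_n\le t<0$ and consider the region $10\e_n\le r\le11\e_n$, $|Y|\le4^{-n}$. The only modes present there are the six pumps of level $n$, with $|A_P|^2\sim\Gamma_n$. Their flat parts are independent with polynomial bounds, so integration by parts in $y$ makes the cross terms in $\int U^2$ negligible. The mean of $U^2$ over the region is therefore $\gtrsim N_n^{3/2}$. By H\"older's inequality,
\[
\|U(t)\|_{L^d}^d\gtrsim N_n^{3d/4}N_n^{-D/2}4^{-n(q+1)}\to\infty .\qquad\qed
\]

\section{Proof of Theorem \ref{main}}
\underline{Step 1: Correction of the earlier blocks.} The error in a fixed block need not decay as $t\uparrow0$. We remove it by an iteration which is local in space. Let $Z_0=0$ and
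\[
Z_{j+1}(t)=\int_t^0\Bigl(E[U]+\partial_{x_1}\Delta Z_j-\partial_{x_1}\bigl((U+Z_j)^3-U^3\bigr)\Bigr)d\tilde t.
\]
Then $E[U+Z_j]=\partial_t(Z_j-Z_{j+1})$.

Let $n$ be large, $m=\lfloor n/9\rfloor$, $\lambda=N_{m+1}^{-2}$ and $t\ge\ti_{n-1}$. Then $|t|\le N_n^{-2}$, $N_{m+1}\le N_n^{1/700}$ and $M_{m-1}\gg\Gamma_{n+1}$. On $\{r\ge\e_{m+1}\}$ we reduce the radius from $\lambda$ to $\lambda/2$ in $\Gamma_{n+1}+1$ equal steps. By \eqref{gev} and Proposition \ref{key} (a), each iteration multiplies the norm of the difference by $O(|t|N_{m+1}^8\Gamma_{n+1}^6)=o(1)$. Thus
\[
\sup_t\|\partial_t(Z_{j+1}-Z_j)\|_{\lambda/2}\le e^{-j}\sup_t\|E[U]\|_\lambda,\qquad j\le\Gamma_{n+1}.
\]
This holds on $\{r\ge\e_{m+1}\}$, where the last norm is at most $1$. It also holds on $\{\e_{m+1}\le r\le2\e_m\}$, where that norm is at most $e^{-\Gamma_n}$ by (b).

On the interval $\mathcal J_n=[\ti_{n-1},\ti_n]$ define
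\[
V=U+\bigl(1-\psi(r/\e_m)\bigr)Z_{\Gamma_n}.
\]
This function is smooth on $\R^d$ and supported in a fixed ball. It may jump at the times $\ti_n$. By the last estimates and Proposition \ref{key}, for every integer $s\ge0$ and $t\in\mathcal J_n$,
\begin{equation}\label{V}
\begin{gathered}
\|V\|_{W^{s,\infty}}\le N_n^{K_s},\qquad\|E[V]\|_{H^s}+\|V(\ti_n+)-V(\ti_n-)\|_{H^s}\le K_se^{-c\Gamma_n},\\
\int^{\ti_n}\|\nabla(V^2)\|_{L^\infty}\,dt=o(\Gamma_n).
\end{gathered}
\end{equation}
Moreover $V-U\to0$ uniformly as $t\uparrow0$. Using the iteration estimate with a fixed $m$, and the supports in (a), we see that $V-U\to0$ also in $C^\infty_{\rm loc}(\R^d\setminus\{0\})$.

\underline{Step 2: The exact solution.} Let $u_L$ solve the equation backward from $u_L(\ti_L)=V(\ti_L-)$, and put $f=u_L-V$. Then
\[
\partial_tf+\partial_{x_1}\Delta f=\partial_{x_1}(3V^2f+3Vf^2+f^3)-E[V].
\]
Assume as a bootstrap hypothesis that $\|f\|_{H^d}\le e^{-\sqrt{\Gamma_n}}$ on $\mathcal J_n$. Integration by parts and the Moser inequalities give
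\[
\Bigl|\frac d{dt}\|f\|_{H^s}\Bigr|\le K_s\bigl(1+\|\nabla(V^2)\|_{L^\infty}\bigr)\|f\|_{H^s}+N_n^{K_s}\|f\|_{H^{s-1}}+\|E[V]\|_{H^s}
\]
on $\mathcal J_n$, where the middle term is absent for $s=0$. The quadratic and cubic terms have been absorbed, since $N_n^{K_s}\|f\|_{W^{1,\infty}}$ is bounded.

By \eqref{V} and Gronwall's inequality, a source in $\mathcal J_j$ or a jump at $\ti_j$ is amplified backward in time by at most $e^{K_so(\Gamma_j)}$. Also $\log N_j=o(\Gamma_j)$. Summing over $j\ge n$, we obtain by induction on $s$
\begin{equation}\label{err}
\|f(t)\|_{H^s}\le K_s\exp(-2^{-s-1}c\Gamma_n),\qquad t\in\mathcal J_n,
\end{equation}
with new constants $K_s$ independent of $L$ and $n$. For $s=d$ this improves the bootstrap hypothesis when $n\ge n_1$, with $n_1$ independent of $L$. Hence $u_L$ exists on $[\ti_{n_1},\ti_L]$ and satisfies \eqref{err} there.

By the Arzel\`a-Ascoli theorem, a subsequence converges locally, with all derivatives, to a real solution $u\in C([\ti_{n_1},0);H^\infty(\R^d))$. By \eqref{err}, $u-V\to0$ in every $H^s$ as $t\uparrow0$. Proposition \ref{key} (d) gives $\|u(t)\|_{L^d}\to\infty$, and (a) gives the convergence away from the origin. The statements on $H^{s_c}$ and $L^\infty$ follow from the embedding $H^{s_c}\subset L^d$ and the conservation of mass. Every sufficiently large $D$ is allowed, and a translation in time completes the proof. \qed

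\end{document}
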